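\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{hyp}[theo]{Assumptions}
\theoremstyle{definition}
\newtheorem{nb}[theo]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\Hh}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[Coarsening in the Becker--D\"oring equations]{The Lifshitz--Slyozov--Wagner law for the Becker--D\"oring equations: an entropy proof and the logarithmic correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the coarsening exponent of the Becker--D\"oring equations for every initial datum of finite supercritical mass. For the classical three-dimensional coefficients, the excess mass is carried at time $t$ by clusters whose volume lies between the orders $t/\log t$ and $t\sqrt{\log t}$, and the free energy decays like $t^{-1/3}$ up to logarithms. The proof rests on an entropy estimate for the clusters that survive. We also show that the resulting upper bound $(\log t/t)^{1/3}$ on the free energy is attained for generic data.
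\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the speed of coarsening in the Becker--D\"oring model of a first-order phase transition. We show that every solution of finite supercritical mass coarsens with the exponent predicted by Lifshitz, Slyozov and Wagner (LSW). We also find the best lower bound on the speed of coarsening that holds for all data, and it contains a logarithm. The main tool is an entropy argument which Alonso and Lods \cite{AL} devised to prove Haff's cooling law for granular gases.

\subsection{Motivation}
Let $c_l(t)\ge0$ be the concentration of clusters made of $l$ monomers. The Becker--D\"oring equations are
\begin{equation}\label{BD}
\dot c_l=J_{l-1}-J_l\quad(l\ge2),\qquad \dot c_1=-J_1-\sum_{l\ge1}J_l,\qquad J_l=a_lc_1c_l-b_{l+1}c_{l+1}.
\end{equation}
They conserve the mass $\rho=\sum_l lc_l$, which we always take finite. We write $x_l\asymp y_l$ when $x_l/y_l$ stays between two positive constants.

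\begin{hyp}\label{H}
There are $\alpha\in[0,1)$, $\gamma\in(0,1)$ and $z_s>0$ such that:
\begin{enumerate}
\item $a_l\asymp l^\alpha$ for $l\ge1$;
\item the ratios $\beta_l=b_l/a_l$, $l\ge2$, tend to $z_s$ and satisfy $\beta_l-\beta_{l+1}\asymp l^{-1-\gamma}$.
\end{enumerate}
\end{hyp}

In particular $\beta_l-z_s\asymp l^{-\gamma}$. The standard example \cite{P1,Ni} is
\begin{equation}\label{pen}
a_l=l^\alpha,\qquad b_l=a_l\,(z_s+q\,l^{-\gamma}),\qquad q>0.
\end{equation}
In three dimensions, \emph{diffusion-controlled} growth corresponds to $\alpha=\gamma=1/3$, and \emph{interface-controlled} growth to $\alpha=2/3$, $\gamma=1/3$.

All the fluxes $J_l$ vanish on the sequences
\[
c^z_l=\frac{a_1z}{a_l}\prod_{j=2}^l\frac z{\beta_j},\qquad z>0,
\]
which have finite mass exactly when $z\le z_s$. We put $\bar c=c^{z_s}$ and $\rho_s=\sum_l l\bar c_l$. The free energy and its dissipation are
\[
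\F=\sum_{l\ge1}\Big(c_l\log\frac{c_l}{\bar c_l}-c_l+\bar c_l\Big),\qquad
\D=\sum_{l\ge1}J_l\log\frac{a_lc_1c_l}{b_{l+1}c_{l+1}} .
\]
Throughout the paper the mass is \emph{supercritical}, and we use the notation
\[
m=\rho-\rho_s>0,\qquad z(t)=c_1(t),\qquad u(t)=z(t)-z_s,\qquad \mu=1-\alpha+\gamma .
\]
By the work of Ball, Carr and Penrose \cite{BCP,BC}, each $c_l(t)$ tends to $\bar c_l$. The excess mass $m$ therefore escapes to larger and larger clusters. The problem is to say how fast.

A cluster of size $l$ grows with mean speed $a_l(z-\beta_l)$. If the excess mass sits at sizes of order $L$, one expects the supersaturation $u$ to be of order $L^{-\gamma}$, and $L$ to double in a time of order $L^\mu$. This leads to the \emph{LSW law} \cite{LS,W}
\begin{equation}\label{lsw}
L\sim t^{1/\mu},\qquad u\sim t^{-\gamma/\mu},\qquad \F\sim t^{-\gamma/\mu}.
\end{equation}
In the two examples above, it says that the radius $L^{1/3}$ grows like $t^{1/3}$ and $t^{1/2}$ respectively.

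Penrose \cite{P2} and Vel\'azquez \cite{V} derived \eqref{lsw} from \eqref{BD} by formal asymptotics. The rigorous results closest to ours are of three kinds.
\begin{enumerate}
\item Lauren\c cot and Mischler \cite{LM}, Niethammer \cite{Ni} and Schlichting \cite{S} obtained the LSW transport equation as a scaling limit of \eqref{BD}. These theorems concern families of solutions on bounded intervals of rescaled time. They do not follow one solution as $t\to\infty$.
\item For the LSW equation itself, Dai and Pego \cite{DP} proved time-averaged upper bounds on the speed of coarsening by the method of Kohn and Otto \cite{KO}. Conlon \cite{Co2} proved pointwise upper and lower bounds under regularity conditions on the initial distribution. Diffusive variants are studied in \cite{Co1,CDW}. No lower bound can hold for all data of the LSW equation, because a Dirac mass is stationary.
\item Rates of convergence for \eqref{BD} are known when $\rho<\rho_s$ \cite{JN,CL,MP,CEL}.
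\end{enumerate}
To the best of our knowledge, no algebraic decay rate for $\F$ has been proved when $\rho>\rho_s$, and it has been an open problem to show that solutions of \eqref{BD} have the exponents in \eqref{lsw}.

\subsection{Main results}
For large $t$ we introduce the two scales
\[
L_-(t)=\Big(\frac t{\log t}\Big)^{1/\mu},\qquad
L_+(t)=t^{1/\mu}(\log t)^{\frac{\gamma}{\mu(1-\alpha)}},
\]
which satisfy $L_+^{1-\alpha}=tL_-^{-\gamma}$. We count the large clusters by
\[
\N(t)=\sum_{l>l_0(t)}c_l(t),\qquad l_0(t)=(\log t)^{2/(1-\gamma)} .
\]
The cutoff $l_0$ only serves to discard the equilibrium population $\bar c$. The letter $C$ denotes positive constants that depend only on $\rho$ and on the coefficients. How large a ``large $t$'' must be depends on the solution.

\begin{theo}\label{main}
Under Assumptions \ref{H}, every solution of \eqref{BD} with mass $\rho>\rho_s$ satisfies, for large $t$,
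\begin{gather}
C^{-1}L_+^{-1}\le \N(t)\le CL_-^{-1},\qquad
C^{-1}L_+^{-\gamma}\le\F(t)\le CL_-^{-\gamma},\label{m1}\\
C^{-1}L_-^{1-\alpha}\le\int_0^tu_+(s)\dd s\le\int_0^t|u(s)|\dd s\le CL_+^{1-\alpha}.\label{m2}
\end{gather}
Moreover, for every $\eta>0$ there is $K$, depending only on $\eta$, $\rho$ and the coefficients, such that for large $t$
\begin{equation}\label{m3}
\sum_{L_-/K\le l\le KL_+}l\,c_l(t)\ge\rho-\rho_s-\eta .
\end{equation}
\end{theo}

Thus the three exponents in \eqref{lsw} are correct, the one for $u$ in the sense of time averages. Nothing beyond finite mass is required of the initial datum. The next result shows that the logarithm in the upper bounds of \eqref{m1} is really present. Let $X_\rho$ be the set of nonnegative sequences of mass $\rho$, with the distance $\sum_l l|c_l-c_l'|$.

\begin{theo}\label{sharp}
Let the coefficients be given by \eqref{pen} with $\alpha+\gamma<1$, and let $\rho>\rho_s$. For all initial data in a dense $G_\delta$ subset of $X_\rho$,
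\[
\limsup_{t\to\infty}L_-(t)\,\N(t)\ge C^{-1},\qquad
\limsup_{t\to\infty}L_-(t)^\gamma\,\F(t)\ge C^{-1}.
\]
In particular, the bound $\F(t)=O(t^{-\gamma/\mu})$ is false for generic data.
\end{theo}

\begin{nb}
Theorem \ref{sharp} covers the diffusion-controlled case. We do not prove that the logarithm in $L_+$ is optimal. We also leave open whether the logarithms disappear for finitely supported data, and whether such solutions approach the LSW profile.
\end{nb}

The method comes from \cite{AL}. There, the entropy production of a granular gas is expressed through the Jacobian of the collision map and estimated by moments. An inequality between entropy and moments turns this estimate into an algebraic bound, and an algebraic bound with any exponent then improves to Haff's law.

In \eqref{BD} the role of the Jacobian is played by
\begin{equation}\label{kappa}
\kappa_l=a_l(\beta_l-\beta_{l+1})\asymp l^{-\mu},
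\end{equation}
the rate at which neighbouring sizes drift apart. This rate is positive and does not involve the unknown $z(t)$. It forces the entropy of the surviving clusters to decrease, whereas the entropy--moment inequality allows only a logarithmic decrease per cluster. Hence the survivors must be large, and so there are few of them. This argument occupies Section \ref{sec:ent}. It says nothing about newly nucleated clusters, but those are negligible as soon as $u$ decays at some algebraic rate. In Section \ref{sec:law} we establish such a rate and then improve it to Theorem \ref{main}. Theorem \ref{sharp} is proved in Section \ref{sec:opt}, and the functional inequalities are collected in the Appendix.

\section{Known facts and first estimates}

A solution of \eqref{BD} is a sequence of continuous nonnegative functions, with locally bounded mass, which satisfies the time-integrated equations. We use the following results of \cite{BCP,BC}; the uniqueness statement is from \cite{LM}.

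\begin{propo}\label{known}
Under Assumptions \ref{H}, every nonnegative datum of finite mass $\rho>\rho_s$ gives rise to a global solution. Every solution conserves mass, is positive for $t>0$, and satisfies
\[
\F(t)+\int_s^t\D(r)\dd r=\F(s)\quad(0\le s\le t),\qquad \lim_{t\to\infty}c_l(t)=\bar c_l\quad(l\ge1).
\]
For the coefficients \eqref{pen} the solution is unique.
\end{propo}

By \eqref{hell} in the Appendix, the terms of $\F$ with $l>K$ add up to at most $CK^{-\gamma}$. So $\F$ is bounded, and continuous for componentwise convergence, on sequences of mass at most $\rho$. Together with the lower bound in \eqref{hell}, this gives
\begin{equation}\label{uF}
u(t)^2\le C\F(t),\qquad \lim_{t\to\infty}\F(t)=0 .
\end{equation}

The first estimate says that clusters cannot grow faster than the supersaturation allows.

\begin{lemma}\label{tail}
For all $\Lambda\ge2$ and $t\ge0$,
\[
\sum_{l\ge3\Lambda}lc_l(t)\le2\sum_{l\ge\Lambda}lc_l(0)+C\Lambda^{\alpha-1}\int_0^tu_+(s)\dd s+C\Lambda^{\alpha-2}\,t .
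\]
\end{lemma}

\begin{proof}
Let $\psi$ be the $C^1$ function which vanishes on $[0,\Lambda]$, has $\psi''=1/\Lambda$ on $[\Lambda,2\Lambda]$, and is affine on $[2\Lambda,\infty)$. Then $\frac l2\mathbf 1_{l\ge3\Lambda}\le\psi_l\le l\mathbf 1_{l\ge\Lambda}$. We sum \eqref{BD} by parts against $\psi$. The boundary term vanishes along a subsequence, because $\sum_K\int_0^t|J_K|<\infty$. Since $\beta_l\ge z_s$, we obtain
\begin{align*}
\frac{\dd}{\dd t}\sum_l\psi_lc_l
&=\sum_{l\ge2}a_lc_l\big[z(\psi_{l+1}-\psi_l)-\beta_l(\psi_l-\psi_{l-1})\big]
\le\Big(u_++\frac{z_s}\Lambda\Big)\sum_{l\ge\Lambda/2}a_lc_l .
\end{align*}
The last sum is at most $C\Lambda^{\alpha-1}$.
\end{proof}

Once $z(t)$ is regarded as given, the equations for $l\ge2$ are linear. For $K\ge3$, let $\A=\A^K(t)$ be the matrix acting on vectors $(f_2,\dots,f_K)$ by
\[
(\A f)_l=z\,(g_{l-1}-g_l)+\beta_{l+1}g_{l+1}-\beta_lg_l,\qquad g_l=a_lf_l,\quad g_1=g_{K+1}=0 .
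\]
Its off-diagonal entries are nonnegative and its column sums are nonpositive. Fix $s\ge0$. Let $f^K$ solve $\dot f=\A f$ with $f(s)=(c_2(s),\dots,c_K(s))$. Let $k^K$ solve $\dot k_l=(\A k)_l+a_1z^2\mathbf 1_{l=2}$ with $k(s)=0$. By comparison, both are nonnegative and increase with $K$, and $f^K+k^K\le c$. We call their limits $f$ and $k$ the \emph{old} and the \emph{new} clusters relative to the time $s$.

For $z\le\beta_3$, define the critical size
\[
l_*(z)=\sup\{l\ge2:\beta_l\ge z\}\ge3 .
\]
It is infinite if $z\le z_s$, and comparable to $(z-z_s)^{-1/\gamma}$ otherwise. The next lemma uses the constant $\delta>0$ of Lemma \ref{equil}. Its barrier is a variant of the metastable states of \cite{P1}.

\begin{lemma}\label{nucl}
One has $c_l=f_l+k_l$ for $l\ge2$. Suppose that $z\le z_+$ on $[s,t]$, where $z_s<z_+\le\beta_3$, and put $l_*=l_*(z_+)$. Then on $[s,t]$
\[
k_l\le c_l^{z_+}\quad(2\le l\le l_*),\qquad k_l\le C\exp\big(-\delta\min(l,l_*)^{1-\gamma}\big)\quad(l\ge2).
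\]
\end{lemma}

\begin{proof}
The difference $c-f^K-k^K$ solves the linear system with zero datum and source $b_{K+1}c_{K+1}$ at $l=K$. Its $\ell^1$ norm is thus at most $CK^{\alpha-1}(t-s)$, which tends to $0$ as $K\to\infty$.

Put $G_l=a_1z_+\prod_{j=2}^l\min(1,z_+/\beta_j)$ and
\[
I_l=z_+G_l-\beta_{l+1}G_{l+1}=G_l\,(z_+-\beta_{l+1})_+ .
\]
The sequence $G$ is nonincreasing, and it is constant from $l_*$ on. The sequence $I$ vanishes for $l<l_*$ and increases afterwards. Therefore
\[
z(G_{l-1}-G_l)+\beta_{l+1}G_{l+1}-\beta_lG_l\le I_{l-1}-I_l\le0\qquad(l\ge2).
\]
Since $G_1\ge a_1z$, comparison gives $a_lk^K_l\le G_l$. Now $G_l=a_lc_l^{z_+}$ for $l\le l_*$, and Lemma \ref{equil} concludes the proof.
\end{proof}

\section{Entropy-based bound on the number of clusters}\label{sec:ent}

\subsection{Entropy production of the survivors}
Fix $0<s<t$ and $K\ge3$. Let $\chi$ solve the adjoint system $\dot\chi=-\A^{T}\chi$ on $[s,t]$, with $\chi_l(t)=1$ for all $l$. Then $0\le\chi_l\le1$. One may think of $\chi_l(r)$ as the probability that a cluster of size $l$ at time $r$ stays in $\{2,\dots,K\}$ until time $t$. The number of survivors
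\[
n=\sum_{l=2}^K\chi_l(r)f^K_l(r)=\sum_{l=2}^Kf^K_l(t)
\]
does not depend on $r$. We define their entropy by
\[
\Hh(r)=\sum_{l=2}^K\chi_l(r)\,f^K_l(r)\log\big(a_lf^K_l(r)\big).
\]
It is differentiable, since $f^K>0$.

\begin{propo}\label{prod}
With $\kappa_l$ given by \eqref{kappa}, one has $\dot\Hh\le-\sum_{l=2}^K\kappa_l\,\chi_lf^K_l$ on $[s,t]$.
\end{propo}

\begin{proof}
Let $g_l=a_lf^K_l$, with $g_1=g_{K+1}=0$. Let $\Phi(x)=x\log x$ and $\Phi_l=\Phi(g_l)$. The equation can be written as
\[
\dot f^K_l=z(g_{l-1}-g_l)+\beta_{l+1}(g_{l+1}-g_l)-(\beta_l-\beta_{l+1})g_l .
\]
Multiply by $\Phi'(g_l)$, and use the convexity of $\Phi$ and the identity $x\Phi'(x)=\Phi(x)+x$. For $\varphi_l=\Phi_l/a_l$ this yields
\begin{align*}
\dot\varphi_l&\le z(\Phi_{l-1}-\Phi_l)+\beta_{l+1}(\Phi_{l+1}-\Phi_l)-(\beta_l-\beta_{l+1})(\Phi_l+g_l)\\
&=(\A\varphi)_l-\kappa_lf^K_l .
\end{align*}
We have $\Hh=\sum_l\chi_l\varphi_l$ with $\chi\ge0$. When this sum is differentiated, the terms containing $\A$ cancel.
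\end{proof}

\subsection{From the entropy to the number of survivors}

\begin{theo}\label{surv}
If $s>0$ and $t-s\ge2$, the old clusters relative to the time $s$ satisfy
\[
\sum_{l\ge2}f_l(t)\le C\Big(\frac{\log(t-s)}{t-s}\Big)^{1/\mu}.
\]
\end{theo}

\begin{proof}
It suffices to bound $n$ uniformly in $K$. At each time, $\chi_lf^K_l/n$ is a probability distribution with mean at most $x=\rho/n$, because $\chi f^K\le c$. By \eqref{kappa}, Proposition \ref{prod} and Jensen's inequality,
\[
\Hh(s)-\Hh(t)\ge C^{-1}n\,(t-s)\,x^{-\mu}.
\]
On the other hand $a_lf^K_l\le C$, so $\Hh(s)\le Cn$. At the final time $\chi=1$, and the entropy--moment inequality \eqref{gibbs} gives
\[
\Hh(t)\ge n\log n-n(1+\log x)-Cn\ge-n\,(C+2\log x).
\]
Hence $t-s\le Cx^\mu(1+\log x)$, where $x\ge2$. Either $x^\mu\ge t-s$, or $\log x\le\mu^{-1}\log(t-s)$. In both cases $x^\mu\ge C^{-1}(t-s)/\log(t-s)$.
\end{proof}

\begin{nb}
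The proof uses the nonlinear coupling only through the bound on the mass. It needs no information on the size or the regularity of $u$.
\end{nb}

\section{Proof of the coarsening law}\label{sec:law}

The link between large clusters and the free energy is the following inequality, which is proved in the Appendix. For $L\ge1$ let
\[
S_L=\sum_{l>L}l^{1-\gamma}\big(c_l+e^{-\delta l^{1-\gamma}}\big),\qquad\text{so that}\quad S_L\le CL^{-\gamma}.
\]

\begin{propo}\label{static}
There is $u_0>0$, depending only on $\rho$ and the coefficients, with the following property. Let $c$ be a positive sequence of mass $\rho$ with $|c_1-z_s|\le u_0$, and let $\Lambda\ge1$ satisfy $\sum_{l>\Lambda}lc_l\le m/2$. Then, for every $L\ge1$,
\begin{align}(c_1-z_s)^2&\le CS_L^2+C\,(L^2+\Lambda^{1-\alpha})\,\D,\label{s1}\\
\F&\le CS_L+C\,(L^2+\Lambda^{1-\alpha})\,\D.\label{s2}
\end{align}
\end{propo}

Set $U(t)=\int_0^t|u(s)|\dd s$, and choose $R\ge2$ with $\sum_{l\ge R}lc_l(0)\le m/8$. By Lemma \ref{tail}, the condition on $\Lambda$ in Proposition \ref{static} holds at time $t$ for
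\begin{equation}\label{Lam}
\Lambda(t)^{1-\alpha}=C_1\Big(R+U(t)+t^{\frac{1-\alpha}{2-\alpha}}\Big),
\end{equation}
where $C_1$ depends only on $\rho$ and the coefficients.

\subsection{A first algebraic rate}

\begin{propo}\label{crude}
There is $\eps_*>0$, depending only on $\rho$ and the coefficients, such that if $\F(t_0)\le\eps_*$, then
\[
\F(t)\le Ct^{-\gamma/3}\quad\text{and}\quad|u(t)|\le Ct^{-\gamma/6}\qquad\text{for all }t\ge t_*,
\]
where $t_*$ depends on the solution only through $R$ and $t_0$.
\end{propo}

\begin{proof}
By \eqref{uF} and the monotonicity of $\F$, we have $|u|\le C\sqrt{\eps_*}\le u_0$ on $[t_0,\infty)$ if $\eps_*$ is small. Hence $U(t)\le Ct_0+C\sqrt{\eps_*}\,t$. Apply \eqref{s2} with $L=t^{1/3}$ and with $\Lambda$ given by \eqref{Lam}. If $\eps_*$ is small enough, then beyond a time determined by $R$ and $t_0$,
\[
\F\le Ct^{-\gamma/3}+\tfrac t2\,\D,\qquad\text{that is,}\qquad \frac{\dd}{\dd t}\big(t^2\F\big)\le Ct^{1-\gamma/3}.
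\]
We integrate this inequality, recall that $\F\le C$, and use \eqref{uF} again.
\end{proof}

By \eqref{uF}, every supercritical solution satisfies the hypothesis for some $t_0$.

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1: upper bound on $\N$.} Split $c$ into old and new clusters relative to the time $t/2$. For large $t$, Proposition \ref{crude} allows us to take $z_+=z_s+Ct^{-\gamma/6}$ in Lemma \ref{nucl}. Then $l_*\ge C^{-1}t^{1/6}\ge l_0(t)$, so $k_l(t)\le Ce^{-\delta(\log t)^2}$ for all $l>l_0(t)$. We bound the clusters with $l>t^{1/\mu}$ by their mass, and the old clusters by Theorem \ref{surv}. This gives
\[
\N(t)\le CL_-^{-1}+Ct^{1/\mu}e^{-\delta(\log t)^2}+\rho\,t^{-1/\mu}\le CL_-^{-1}.
\]

\emph{Step 2: upper bound on $\F$.} By H\"older's inequality,
\begin{equation}\label{Sl0}
S_{l_0}\le\rho^{1-\gamma}\N^\gamma+Ce^{-\delta(\log t)^2/2}\le CL_-^{-\gamma}.
\end{equation}
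Since $u\to0$, we have $l_0^2+\Lambda^{1-\alpha}=o(t)$. So \eqref{s2} with $L=l_0$ gives $\F\le CL_-^{-\gamma}+\frac t2\D$ for large $t$. Equivalently, $\frac{\dd}{\dd t}(t^2\F)\le CtL_-^{-\gamma}$. As $\gamma/\mu<1$, integration yields $\F\le CL_-^{-\gamma}$ for large $t$.

\emph{Step 3: upper bound on $U$.} As in \cite{KO}, we control the growth of a length by the time integral of the dissipation. Put $V(t)=L_+^{1-\alpha}=tL_-^{-\gamma}$. Since $\mu<2-\alpha$, we have $l_0^2+\Lambda^{1-\alpha}\le C(U+V)$ for large $t$. For $r\in[t/2,t]$, inequalities \eqref{s1} and \eqref{Sl0} give
\[
|u(r)|\le CL_-(t)^{-\gamma}+C\sqrt{(U(t)+V(t))\,\D(r)} .
\]
By Step 2, $t\int_{t/2}^t\D\le t\,\F(t/2)\le CV(t)$. The Cauchy--Schwarz and Young inequalities then show that, for every $\eps\in(0,1)$,
\[
U(t)-U(t/2)\le CV(t)+C\sqrt{(U(t)+V(t))V(t)}\le\eps U(t)+C\eps^{-1}V(t).
\]
We also have $V(t/2)\le\lambda V(t)$ with $\lambda=2^{-(1-\alpha)/\mu}<1$. Choose $\eps=(1-\lambda)/2$. The ratio $x=U/V$ then satisfies
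\[
x(t)\le\frac{2\lambda}{1+\lambda}\,x(t/2)+C
\]
for large $t$. Hence $\limsup x\le C$, which is the upper bound in \eqref{m2}.

\emph{Step 4: location of the excess mass and lower bounds.} Note that $t\,L_\pm^{\alpha-2}\to0$. Lemma \ref{tail} with Step 3, and inequality \eqref{young} with Step 2, give for fixed $K\ge1$
\[
\sum_{l>KL_+}lc_l\le CK^{\alpha-1}+o(1),\qquad \sum_{l<L_-/K}lc_l\le\rho_s+CK^{-\gamma}+o(1).
\]
This proves \eqref{m3}. Now fix $K$ so that these two sums are at most $m/4$ and $\rho_s+m/4$ for large $t$. A mass of at least $m/2$ then lies in $[L_-/K,KL_+]$. Since $L_-/K>l_0$, we get $\N\ge m/(2KL_+)$. Inequality \eqref{young} with $L=KL_+$ gives $\F\ge C^{-1}L_+^{-\gamma}$. Finally, Lemma \ref{tail} with $\Lambda=L_-/(3K)$ gives
\[
\frac m2\le o(1)+CL_-^{\alpha-1}\int_0^tu_+(s)\dd s,
\]
which is the lower bound in \eqref{m2}.\qed

\section{Optimality of the logarithm}\label{sec:opt}

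In this section the coefficients are given by \eqref{pen} with $\alpha+\gamma<1$. We add to a given datum a small mass of very large clusters, all of the same size. We show that they absorb the whole excess mass, and then need a logarithmically long time to spread. The idea that small changes in the tail govern the asymptotics is familiar from the work of Niethammer and Pego \cite{NP} on the LSW equation.

We need one stability property. \emph{If data of mass at most $\rho$ converge componentwise, then so do the solutions at every time.} Indeed, the functions $c_l$ are equicontinuous. Since $a_l,b_l=o(l)$, one can pass to the limit in \eqref{BD} along subsequences, and uniqueness identifies the limit.

\begin{propo}\label{stall}
There are $\eps_0,\theta>0$, depending only on $\rho$ and the coefficients, with the following property. Let $0<\eps\le\eps_0$, and let $c^0\ge0$ be finitely supported with mass $\rho-\eps$. For an integer $\Lambda$, put $n=\eps/\Lambda$ and $T=\theta\,n^{-\mu}\log\Lambda$. If $\Lambda$ is large enough, the solution with datum $c_l(0)=c^0_l+n\mathbf 1_{l=\Lambda}$ satisfies
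\[
\N(T)\ge n/2,\qquad \F(T)\ge C^{-1}n^\gamma .
\]
\end{propo}

\begin{proof}
We take $\eps_0\le m/8$ and $\theta\le1$. The symbol $o(1)$ refers to $\Lambda\to\infty$, with $\eps$ and $c^0$ fixed. The constants $C$ do not depend on $\eps$, $c^0$, $\theta$ or $\Lambda$.

\emph{Step 1: trajectories.} Let $X$ be the Markov chain which jumps from $l\ge2$ to $l+1$ at rate $a_lz(t)$ and to $l-1$ at rate $b_l$, and which is absorbed at $1$. It does not explode, since the rates are sublinear. By Lemma \ref{nucl} with $s=0$, the sequence $(c_l(t))_{l\ge2}$ is a superposition of laws of $X_t$. Trajectories start at time $0$ from size $l$ with weight $c_l(0)$, and at time $s$ from size $2$ with weight $a_1z(s)^2\dd s$.

Put $t_1=\Lambda^{(1-\alpha)/2}$. We call \emph{seeds} the trajectories starting from size $\Lambda$, \emph{early} the other trajectories starting before time $t_1$, and \emph{late} the remaining ones.

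Define $y(1)=0$ and $y(l+1)=y(l)+1/a_l$, so that $y(l)\asymp l^{1-\alpha}$ for $l\ge2$. Let $\Pi$ be the piecewise linear function on $[1,\infty)$ with $\Pi(y(l))=b_l/a_{l-1}-z_s$. By \eqref{pen}, $\Pi$ is bounded and
\begin{equation}\label{Pi}
-\Pi'(y)\asymp y^{-p},\qquad p=\frac\mu{1-\alpha}.
\end{equation}
A trajectory starting at time $s$ satisfies, until absorption,
\begin{equation}\label{mart}
y(X_t)=y(X_s)+\int_s^t\big[u(r)-\Pi(y(X_r))\big]\dd r+M_t .
\end{equation}
Here $M$ is a martingale with jumps at most $1$ and predictable quadratic variation at most $CT$ on $[s,T]$.

Let $\eta=(1-\alpha-\gamma)/8$ and $\omega=\Lambda^{1-\alpha-2\eta}$. Call a trajectory \emph{regular} if $|M|\le\omega$ up to time $T$. Bernstein's inequality for martingales \cite[Lemma 2.1]{vdG} bounds the probability of being irregular by
\[
2\exp\Big(-\frac{\omega^2}{2(CT+\omega)}\Big)\le2\exp(-\Lambda^\eta)
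\]
for large $\Lambda$. We used here that $\omega^2=\Lambda^{\mu+4\eta}$.

\emph{Step 2: where the mass can be.} The solution with datum $c^0$ is supercritical, so its free energy is less than $\eps_*$ at some time $t_0$. By stability and the continuity of $\F$, our solution has $\F(t_0)\le\eps_*$ for large $\Lambda$. Since $\eps\le m/8$, the number $R$ can be chosen independently of $\Lambda$. Proposition \ref{crude} therefore gives $z\le z_+:=z_s+Ct_1^{-\gamma/6}$ on $[t_1,T]$, and $l_*(z_+)$ is at least a positive power of $\Lambda$.

Fix $\sigma>(\mu+1)/(1-\alpha)$. The following statements hold uniformly for $t\in[t_1,T]$.
\begin{itemize}
\item Sizes above $\Lambda^\sigma$ carry a mass $o(1)$, by Lemma \ref{tail}.
\item Seeds and early trajectories have total weight at most $Ct_1$. So the irregular ones carry a mass $o(1)$ at sizes below $\Lambda^\sigma$.
\item Late trajectories are the new clusters relative to the time $t_1$. By Lemmas \ref{nucl} and \ref{equil}, they carry together with the monomers a mass at most $\rho_s+o(1)$. Only $o(1)$ of this mass lies at sizes above $\Lambda$.
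\end{itemize}
Consequently,
\begin{equation}\label{carry}
\text{regular seeds and regular early trajectories carry a mass at least }m-o(1).
\end{equation}

\emph{Step 3: the seeds stay together.} Let $Y$ solve $\dot Y=u-\Pi(Y)$ with $Y(0)=y(\Lambda)$, and put $\tau(t)=\int_0^tY(r)^{-p}\dd r$. Let $T'\le T$ be the largest time up to which
\begin{equation}\label{stop}
Y\ge y(\Lambda)/4\qquad\text{and}\qquad\tau\le\eta_1\log\Lambda ,
\end{equation}
where $\eta_1>0$ is fixed below. On $[0,t_1]$ we have $Y=(1+o(1))\,y(\Lambda)$ and $\tau=o(1)$. Hence $T'>t_1$.

For a regular seed, \eqref{Pi} and \eqref{mart} give
\[
|y(X_t)-Y(t)|\le\omega+C\int_0^tY(r)^{-p}\,|y(X_r)-Y(r)|\dd r
\]
as long as $y(X)\ge Y/2$. By Gronwall's lemma, the left side is at most $\omega\Lambda^{C\eta_1}$. We fix $\eta_1$ so that $C\eta_1\le\eta$. Then $y(X_t)=(1+o(1))Y(t)$ on $[0,T']$. The regular seeds have weight at least $n/2$, so their mass is comparable to $nY^{1/(1-\alpha)}$. Since this mass is at most $\rho$,
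\begin{equation}\label{Yup}
Y\le Cn^{\alpha-1}\qquad\text{on }[0,T'].
\end{equation}

\emph{Step 4: the early clusters disappear.} Consider a regular early trajectory starting at time $s$, and put $\Delta_t=Y(t)-y(X_t)+M_t-\omega$. Then $\Delta_t\le Y(t)-y(X_t)$ and $\Delta_s=(1+o(1))\,y(\Lambda)$. By \eqref{Pi} and \eqref{mart}, the function $\Delta$ is absolutely continuous until absorption, and
\[
\dot\Delta=\Pi(y(X))-\Pi(Y)\ge C^{-1}Y^{-p}\Delta
\]
as long as $\Delta\ge0$. So if such a trajectory has not been absorbed at a time $t\in[t_1,T']$, then
\begin{equation}\label{alt1}
Y(t)\ge\tfrac12\,y(\Lambda)\,e^{\tau(t)/C}.
\end{equation}
If \eqref{alt1} fails, all regular early trajectories have been absorbed. By \eqref{carry}, the regular seeds then carry a mass at least $m/2$, and so
\begin{equation}\label{alt2}
Y(t)\ge C^{-1}n^{\alpha-1}.
\end{equation}
We choose $\eps_0$ so small that the right side of \eqref{alt2} exceeds $y(\Lambda)$. In both cases $Y\ge y(\Lambda)/2$.

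By \eqref{Yup}, inequality \eqref{alt1} fails as soon as $\tau(t)$ exceeds some constant $C_\eps\ge1$ independent of $\Lambda$. From then on \eqref{alt2} holds, so that $\dot\tau\le Cn^\mu$. Therefore
\[
\tau(T')\le C_\eps+Cn^\mu T=C_\eps+C\theta\log\Lambda<\eta_1\log\Lambda,
\]
provided that $\theta$ is small and $\Lambda$ is large. Both inequalities in \eqref{stop} are strict at time $T'$, and hence $T'=T$.

\emph{Step 5: conclusion.} At time $T$ the regular seeds have size at least $\Lambda/C>l_0(T)$. Thus $\N(T)\ge n/2$. By \eqref{Yup}, we have $\tau(T)\ge C^{-1}\theta\log\Lambda>C_\eps$, so no regular early trajectory is left. Step 2 and \eqref{Yup} then show that all the mass but $o(1)$ lies at sizes below $C/n$. Inequality \eqref{young} gives $\F(T)\ge C^{-1}n^\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
In Proposition \ref{stall}, $nL_-(T)\to(\theta/\mu)^{1/\mu}$ as $\Lambda\to\infty$. So there is $\nu>0$, depending only on $\rho$ and the coefficients, such that for large $\Lambda$
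\begin{equation}\label{open}
L_-(t)\,\N(t)>\nu\qquad\text{and}\qquad L_-(t)^\gamma\,\F(t)>\nu
\end{equation}
at the time $t=T$. For $j\ge3$, let $O_j$ be the set of data in $X_\rho$ for which \eqref{open} holds at some time $t\ge j$. It is open by the stability property.

It is also dense. Any $c\in X_\rho$ can be approximated by a finitely supported $c^0$ of mass $\rho-\eps$, with $\eps$ arbitrarily small. Adding the seeds moves $c^0$ by a distance $\eps$, whatever $\Lambda$ is, and the result lies in $O_j$ for large $\Lambda$. Since $X_\rho$ is complete, Baire's theorem shows that $\bigcap_jO_j$ is dense.
\end{proof}

\appendix
\section{Inequalities between entropy, moments and dissipation}

For $z\in[z_s/2,\beta_3]$, let $c^{*}_l=c^z_l\,\mathbf 1_{l\le l_*(z)}$ be the equilibrium truncated at the critical size.

\begin{lemma}\label{equil}
One has $\bar c_l\ge e^{-Cl^{1-\gamma}}$. Moreover, there is $\delta>0$ such that, for all $z\in[z_s/2,\beta_3]$,
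\[
c^*_l\le Ce^{-\delta l^{1-\gamma}},\qquad \sum_{l\ge1}l\Big(\sqrt{c^*_l}-\sqrt{\bar c_l}\Big)^2\le C(z-z_s)^2 .
\]
\end{lemma}

\begin{proof}
The lower bound follows from $\log(\beta_j/z_s)\le Cj^{-\gamma}$. If $j\le l\le l_*(z)$, then $\log(z/\beta_j)\le-(\beta_j-\beta_l)/\beta_2$. Moreover,
\[
\sum_{j=2}^l(\beta_j-\beta_l)=\sum_{i=2}^{l-1}(i-1)(\beta_i-\beta_{i+1})\ge C^{-1}l^{1-\gamma}-C .
\]
This proves the bound on $c^*$, which includes the case $c^*=\bar c$. For $l\le l_*$, the identity $c_l^z=(z/z_s)^l\bar c_l$ gives
\[
\Big|\sqrt{c^*_l}-\sqrt{\bar c_l}\Big|\le Cl\,|z-z_s|\max\Big(\sqrt{c^*_l},\sqrt{\bar c_l}\Big).
\]
For $l>l_*$ we have $z-z_s>\beta_l-z_s$, so $\bar c_l\le C(z-z_s)^2l^{2\gamma}\bar c_l$. Summing over $l$ gives the last claim.
\end{proof}

The first inequality of the next lemma is classical. It is the discrete counterpart of the entropy--moment inequality in \cite[Appendix]{AL}.

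\begin{lemma}
If $(p_l)$ is a finitely supported probability distribution on the positive integers with mean at most $x$, then
\begin{equation}\label{gibbs}
-\sum_lp_l\log p_l\le1+\log x .
\end{equation}
If $c\ge0$ has mass at most $\rho$, then for all $l\ge1$ and $L\ge1$,
\begin{gather}
\big(\sqrt{c_l}-\sqrt{\bar c_l}\big)^2\le c_l\log\frac{c_l}{\bar c_l}-c_l+\bar c_l\le Cl^{1-\gamma}\big(\sqrt{c_l}-\sqrt{\bar c_l}\big)^2,\label{hell}\\
\sum_{l\le L}lc_l\le\rho_s+CL^\gamma\F+CL^{-\gamma}.\label{young}
\end{gather}
\end{lemma}

\begin{proof}
The numbers $q_l=x^{-1}e^{-l/x}$ add up to at most $1$. Hence $\sum_lp_l\log(p_l/q_l)\ge0$, which gives \eqref{gibbs}.

Let $h(w)=w\log w-w+1$. Then $(\sqrt w-1)^2\le h(w)\le C(\sqrt w-1)^2(1+\log^+w)$. Since $\log^+(c_l/\bar c_l)\le Cl^{1-\gamma}$ by Lemma \ref{equil}, this proves \eqref{hell}.

Finally, $h(w)\ge\xi w-(e^\xi-1)$ for every real $\xi$. We apply this to the terms of $\F$ with $l\le L$, taking $\xi=\lambda l$ and $\lambda=\frac\delta2L^{-\gamma}$. As $\lambda l\le\frac\delta2l^{1-\gamma}$, Lemma \ref{equil} gives
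\[
\F\ge\lambda\sum_{l\le L}lc_l-\lambda\rho_s-\lambda^2\sum_{l\le L}l^2e^{\lambda l}\bar c_l\ge\lambda\Big(\sum_{l\le L}lc_l-\rho_s\Big)-C\lambda^2 ,
\]
which is \eqref{young}.
\end{proof}

The next estimate is a discrete Hardy inequality. Inequalities of this type were used for subcritical solutions in \cite{CL,CEL}, and the comparison with a quasi-stationary state through the dissipation appears in \cite{JN,Ni}. The term $l^{-1-\gamma}$ keeps the weight positive at the critical size.

\begin{lemma}\label{hardy}
Let $c$ be a positive sequence of finite mass with $z=c_1\in[z_s/2,\beta_3]$. Put $e_l=(\sqrt{c_l}-\sqrt{c^*_l})^2$, so that $e_1=0$. Then
\[
\sum_{l\ge2}l^\alpha e_l\Big[(z-\beta_l)^2+l^{-1-\gamma}\Big]\le C\D .
\]
\end{lemma}

\begin{proof}
Put $w_l=\sqrt{a_l}\,(\sqrt{c_l}-\sqrt{c^*_l})$, $\zeta=\sqrt z$ and $r_l=\sqrt{\beta_l}$. The sequence $w$ is square summable. For $l\ne l_*$ we have
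\[
\zeta w_l-r_{l+1}w_{l+1}=\sqrt{a_lzc_l}-\sqrt{b_{l+1}c_{l+1}} .
\]
Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, it follows that
\begin{equation}\label{edges}
\sum_{l\ne l_*}(\zeta w_l-r_{l+1}w_{l+1})^2\le\D/4 .
\end{equation}
For real $x$ and $y$ one has $(\zeta x-ry)^2=(\zeta-r)(\zeta x^2-ry^2)+\zeta r(x-y)^2$. Dropping the last term, and using $w_1=0$, we obtain
\[
\sum_{l\ge2}w_l^2\Big[\zeta(\zeta-r_{l+1})\mathbf 1_{l\ne l_*}+r_l(r_l-\zeta)\mathbf 1_{l\ne l_*+1}\Big]\le\D/4 .
\]
If $l_*$ is finite, then $r_{l_*}\ge\zeta>r_{l_*+1}$. So the bracket is nonnegative at $l=l_*$. At every other $l$ it is at least
\[
(\zeta-r_l)^2+\zeta(r_l-r_{l+1})\ge C^{-1}\big[(z-\beta_l)^2+l^{-1-\gamma}\big].
\]
This bounds all the terms in the statement except the one with $l=l_*$, when $l_*$ is finite. For that term, $(z-\beta_{l_*})^2\le Cl_*^{-1-\gamma}$, and \eqref{edges} gives $w_{l_*}^2\le Cw_{l_*-1}^2+C\D$. So it is controlled by the term with $l=l_*-1\ge2$ and by $\D$.
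\end{proof}

\begin{proof}[Proof of Proposition \ref{static}]
Write $z=c_1$ and $u=z-z_s$. Take $u_0$ so small that $z\in[z_s/2,\beta_3]$, and set $\E=\sum_ll^{1-\gamma}e_l$. By Lemma \ref{equil} and \eqref{hell},
\begin{equation}\label{FE}
\E\le\sum_lle_l\le C,\qquad \F\le C(\E+u^2).
\end{equation}
We estimate the terms of $\E$ with $l\le L$ by Lemma \ref{hardy}, and the others by $e_l\le c_l+c_l^*$. This gives $\E\le CL^2\D+CS_L$. Since $\E\le C$, we have in fact
\begin{equation}\label{EE}
\E\le CS_L+CL^2\D,\qquad \E^2\le CS_L^2+CL^2\D .
\end{equation}

Next, the triangle inequality and Lemma \ref{equil} give
\[
\Big(\sum_{l\le\Lambda}le_l\Big)^{1/2}\ge\sqrt{\rho_s+m/2}-\sqrt{\rho_s}-C|u| .
\]
If $u_0$ is small, then $\sum_{l\le\Lambda}le_l\ge2m_1$ for some $m_1>0$ depending only on $\rho$ and the coefficients. Define $L_1$ by $L_1^\gamma\E=m_1$. Then $\sum_{l\le L_1}le_l\le m_1$, and hence $\sum_{L_1<l\le\Lambda}le_l\ge m_1$. For $l>L_1$ with $l\ge2$, we have $|u|\le|z-\beta_l|+Cl^{-\gamma}\le|z-\beta_l|+C\E$. By Lemma \ref{hardy} and \eqref{FE},
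\[
m_1u^2\le C\sum_{2\le l\le\Lambda}le_l\big[(z-\beta_l)^2+\E^2\big]\le C\Lambda^{1-\alpha}\D+C\E^2 .
\]
Together with \eqref{EE}, this is \eqref{s1}. Inequality \eqref{s2} then follows from \eqref{FE}, \eqref{EE} and the bound $S_L\le C$.
\end{proof}

\end{document}
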